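\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbf{T}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[On Littlewood type inequalities]{On Littlewood type inequalities for exponential sums with complex coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an exponential sum with $N$ distinct frequencies and complex coefficients of modulus at least one has $L^1$ norm at least $\frac{4}{\pi^2}\log N+\frac34$. This determines the best constant in Littlewood's inequality for complex coefficients, and proves the sharp Littlewood conjecture, for every $N$, up to an additive error of $\frac14$. We also find the best constant in a two-sided Hardy inequality with arbitrary frequencies. The proofs are based on a subharmonic minorant.
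\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\T=\R/2\pi\Z$ and let $\sigma$ be its Haar probability measure. We write $\int_\T F=\int_\T F\,d\sigma$ and $\|F\|_1=\int_\T|F|$. By an \emph{exponential sum with $N$ terms} we mean a function
\begin{equation}\label{f}
f(x)=\sum_{k=1}^N a_ke^{in_kx},\qquad a_k\in\C,\quad n_k\in\Z,\quad n_1<n_2<\dots<n_N.
\end{equation}
The model example is the Dirichlet kernel $D_N(x)=\sum_{k=1}^Ne^{ikx}$, for which $\|D_N\|_1=\frac4{\pi^2}\log N+O(1)$.

Hardy and Littlewood \cite{HL} asked whether $D_N$ has the least norm among the sums \eqref{f} with $a_k=1$. The \emph{sharp Littlewood conjecture}, as stated by Klemes \cite{Kl}, asserts that
\begin{equation}\label{conj}
\|f\|_1\ge\|D_N\|_1\qquad\text{whenever } |a_1|=\dots=|a_N|=1.
\end{equation}
Klemes proved \eqref{conj} for consecutive frequencies and coefficients $\pm1$. The order of growth $\log N$ was established by Konyagin \cite{Ko} and by McGehee, Pigno and Smith \cite{MPS}. The latter authors proved the generalized Hardy inequality
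\begin{equation}\label{mps}
\sum_{k=1}^N\frac{|a_k|}{k}\le 30\,\|f\|_1,
\end{equation}
which gives
\begin{equation}\label{lit}
\|f\|_1\ge C\log N\qquad\text{whenever } |a_1|,\dots,|a_N|\ge1
\end{equation}
with $C=1/30$. Stegeman \cite{St} and Yabuta \cite{Ya} raised the constant to about $0.129$. We know of no better published constant for general coefficients.

More is known when all $a_k$ are equal to $1$. In that case Bloom and Green \cite{BG} obtained the asymptotic constant $0.1709\ldots$. In a very recent preprint Alsalem \cite{Al} announces the asymptotic constant $4/\pi^2$, the inequality \eqref{conj} for $a_k=1$ and large $N$, and a structure theorem for sets of integers whose exponential sums have small norm.

We treat arbitrary complex coefficients and all $N$. We prove that the best constant in \eqref{lit} is $C=4/\pi^2$. More precisely, if $|a_k|\ge1$, then
\[
\|f\|_1\ge\frac4{\pi^2}\log N+\frac34\ge\|D_N\|_1-\frac14\qquad(\text{Theorem~\ref{main1}}).
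\]
With no condition on the coefficients, we prove the sharp inequality
\[
\sum_{k=1}^N|a_k|\left(\frac1k+\frac1{N+1-k}\right)\le\frac{\pi^2}2\|f\|_1\qquad(\text{Theorem~\ref{main2}}).
\]
As applications we obtain sharp estimates for sums of cosines with arbitrary phases (Corollary~\ref{cos}) and for sums with real frequencies (Corollary~\ref{realfr}).

The method comes from the study of sharp Riesz type inequalities. Kalaj \cite{Ka}, following Pichorides \cite{Pi} and Hollenbeck and Verbitsky \cite{HV}, derives such inequalities from pointwise estimates that contain a (pluri)subharmonic term, which is then removed by the sub-mean value property. We use this idea at every moment of a process that consumes the sum \eqref{f} from both ends. The other main ingredient is the tracial joint spectral measure of Hein\"avaara \cite{He}.

\section{Main results}
Our first theorem gives the best constant in \eqref{lit}.

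\begin{theorem}\label{main1}
Let $N\ge1$ and let $f$ be an exponential sum \eqref{f} with $|a_k|\ge1$ for all $k$. Then
\begin{equation}\label{eq1}
\|f\|_1\ge\frac4{\pi^2}\log N+\frac34.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor1}
Under the same assumptions, $\|f\|_1\ge\|D_N\|_1-\frac14$. The constant $4/\pi^2$ in \eqref{eq1} cannot be increased.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor1}]
Both statements follow from \eqref{eq1} and the classical bound
\begin{equation}\label{leb}
\|D_N\|_1\le\frac4{\pi^2}\log N+1,
\end{equation}
which we recall. By Szeg\H{o}'s formula \cite{Sz},
\[
\|D_N\|_1=\frac{16}{\pi^2}\sum_{\nu=1}^\infty\frac1{4\nu^2-1}\sum_{j=1}^{\nu N}\frac1{2j-1}.
\]
By convexity, $\sum_{\nu<j\le\nu N}\frac1{2j-1}\le\int_\nu^{\nu N}\frac{dt}{2t}=\frac12\log N$. Since $\sum_\nu(4\nu^2-1)^{-1}=\frac12$, we get $\|D_N\|_1-\|D_1\|_1\le\frac4{\pi^2}\log N$.
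\end{proof}

\begin{remark}
We do not prove \eqref{conj} itself, since the error $\frac14$ remains. For $a_k=1$ and large $N$, the inequality announced in \cite{Al} is stronger than Corollary~\ref{cor1}. What is new in Theorem~\ref{main1} is that the phases and the sizes of the coefficients are free, and that the bound is explicit for every $N$. No result of \cite{Al} or \cite{BG} is used below.
\end{remark}

The weights in \eqref{mps} see only one end of the spectrum, while both ends contribute to the norm of $D_N$. The following symmetric inequality accounts for the whole leading term of $\|D_N\|_1$.

\begin{theorem}\label{main2}
Every exponential sum \eqref{f} satisfies
\begin{equation}\label{eq2}
\sum_{k=1}^N|a_k|\left(\frac1k+\frac1{N+1-k}\right)\le\frac{\pi^2}2\|f\|_1.
\end{equation}
The constant $\pi^2/2$ is the best one that is independent of $N$.
\end{theorem}

\subsection{Application to sums of cosines}
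\begin{corollary}\label{cos}
Let $T(x)=\sum_{k=1}^Mb_k\cos(n_kx+\theta_k)$, where $b_k,\theta_k\in\R$ and $n_1>\dots>n_M>0$ are integers. Then
\[
\sum_{k=1}^M\frac{|b_k|}k\le\frac{\pi^2}2\|T\|_1.
\]
If $|b_k|\ge1$ for all $k$, then $\|T\|_1\ge\frac2{\pi^2}\log(2M)+\frac38$. The constants $\pi^2/2$ and $2/\pi^2$ are sharp.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cos}]
The function $2T$ is an exponential sum with $2M$ terms, whose coefficients have moduli $|b_1|,\dots,|b_M|,|b_M|,\dots,|b_1|$. Apply Theorems~\ref{main2} and~\ref{main1} to it. For the sharpness take $T=\sum_{j=1}^M\cos(2j-1)x$. Then $|2T(x)|=|D_{2M}(2x)|$, and we can use \eqref{leb}.
\end{proof}

\subsection{Application to real frequencies}
\begin{corollary}\label{realfr}
Theorems~\ref{main1} and~\ref{main2} remain true for $f(x)=\sum_{k=1}^Na_ke^{i\lambda_kx}$ with real $\lambda_1<\dots<\lambda_N$, if $\|f\|_1$ is replaced by $\lim_{L\to\infty}\frac1{2L}\int_{-L}^L|f(x)|\,dx$.
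\end{corollary}

\begin{proof}[Proof of Corollary~\ref{realfr}]
The argument is a standard transference; for \eqref{mps} with real frequencies see \cite{JKS} and its references. Write $\lambda_k=\langle\nu_k,\omega\rangle$, where $\nu_k\in\Z^d$ and $\omega\in\R^d$ has rationally independent coordinates. Put $F(y)=\sum a_ke^{i\langle\nu_k,y\rangle}$. By the Kronecker--Weyl theorem the limit above equals $\int_{\T^d}|F|$.

Choose $\omega_j\in\Z^d$ with $\omega_j=j\omega+O(1)$. For each fixed $\nu\ne0$ in $\Z^d$ and all large $j$, the number $\langle\nu,\omega_j\rangle$ is nonzero and has the sign of $\langle\nu,\omega\rangle$. Hence, for large $j$, the function $F(x\omega_j)$ is a sum \eqref{f} with the coefficients in the same order. Also $\int_\T H(x\omega_j)\to\int_{\T^d}H$ for all trigonometric polynomials $H$, and therefore for all continuous $H$. Take $H=|F|$.
\end{proof}

\section{Strategy of the proofs}
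\begin{definition}
A \emph{subharmonic minorant} of a function $K:\C\to\R$ is a subharmonic function on $\C$ which nowhere exceeds $K$.
\end{definition}

The pointwise estimate behind both theorems is
\begin{equation}\label{minor}
2\log|1+z|\le K(z):=\log(1+|z|^2)+\frac{2\Re z}{1+|z|^2},\qquad z\in\C.
\end{equation}
It is the inequality $\log(1+y)\le y$ for $y=2\Re z/(1+|z|^2)$. So $2\log|1+z|$ is a subharmonic minorant of $K$, and it touches $K$ exactly on the imaginary axis.

For $c\ge0$, let $f_c$ be obtained from $f$ by removing coefficients of total modulus $c$ from each end of the spectrum. We look for a function $\Psi(c,\zeta)\ge0$ which depends only on $c$ and $|\zeta|$, satisfies $\Psi(0,\zeta)=|\zeta|$, and makes $\int_\T\Psi(c,f_c)$ decrease quickly in $c$. The use of such an auxiliary function is in the spirit of Burkholder's method \cite{Bu}. Since only $|f_c|$ is involved, we may recentre the spectrum at every moment. For this reason the gaps between the frequencies play no role. After recentring, the removal subtracts a multiple of $2\cos mx$ from a trigonometric polynomial $P$ of degree $m$. So the task is to estimate from below the mean of $U_c(P(x),2\cos mx)$, where
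\begin{equation}\label{U}
U_c(\zeta,b)=-\partial_c\Psi(c,\zeta)+b\,\partial_t\Psi(c,\zeta),\qquad t=\Re\zeta,\quad b\in\R.
\end{equation}

For real $P$, the following theorem will allow us to replace the pair $(P(x),mx)$ by the pair $(2\Re(e^{-i\alpha}z),\alpha)$, where $\alpha$ is uniformly distributed and independent of $z$.

\begin{theorem}[{Hein\"avaara \cite[Theorem~1.4]{He}}]\label{hein}
Let $A_1,A_2$ be Hermitian $n\times n$ matrices. There is a positive measure $\mu_{A_1,A_2}$ on $\R^2$ with the following property. If $g:\R\to\R$ is measurable, $g(t)/t$ is locally integrable, and $Hg(t)=\int_0^1g(\tau t)\frac{1-\tau}\tau\,d\tau$, then for all real $y_1,y_2$
\begin{equation}\label{eqhein}
\tr\,(Hg)(y_1A_1+y_2A_2)=\int_{\R^2}g(y_1z_1+y_2z_2)\,d\mu_{A_1,A_2}(z_1,z_2).
\end{equation}
\end{theorem}

We apply \eqref{minor} in the variable $z$, and then the sub-mean value property. The case of complex $P$ is reduced to the real case by a comparison with the heat equation.

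\section{Proof of Theorem~\ref{main1}}
We begin with the motivation for the choice of $\Psi$. For $1/N\ll|x|\ll1$, the recentred Dirichlet kernel is close to $2\Re(e^{-i\alpha}z)$, with $z=i/x$ and a rapidly rotating angle $\alpha=Nx/2$. This $z$ lies on the contact set of \eqref{minor}. We therefore choose $\Psi$ so that averaging $U_c$ over $\alpha$ gives a mixture of dilates of $K$. This leads to the functions
\[
v(t)=\int_0^\infty e^{-s-t^2/s}\,ds,\qquad w(t)=\int_t^\infty v(s)\,ds\qquad(t\ge0)
\]
and to the definition
\begin{equation}\label{Psi}
\Psi(c,\zeta)=\frac4{\pi^2}\int_0^\infty w(c\xi)\log(1+|\zeta|^2\xi^2)\frac{d\xi}{\xi^2},\qquad c\ge0,\ \zeta\in\C.
\end{equation}
The next lemma is proved in the Appendix.

\begin{lemma}\label{vw}
The functions $v$ and $w$ are positive and decay exponentially. Moreover
\begin{enumerate}
\item[(a)] $w(0)=\pi/4$ and $\int_0^\infty w=1/2$;
\item[(b)] $v\ge\frac4\pi w$;
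\item[(c)] $\displaystyle\int_\T2|\cos\alpha|\,w\Big(\frac t{2|\cos\alpha|}\Big)d\sigma(\alpha)=e^{-t}$ for $t>0$.
\end{enumerate}
\end{lemma}

By dominated convergence, $\Psi$ is continuous on $[0,\infty)\times\C$ and continuously differentiable for $c>0$. Since $\int_0^\infty\xi^{-2}\log(1+\xi^2)\,d\xi=\pi$, we have $\Psi(0,\zeta)=|\zeta|$. For $c>0$ the function \eqref{U} is
\begin{equation}\label{U2}
U_c(\zeta,b)=\frac4{\pi^2}\int_0^\infty\left[v(c\xi)\frac{\log(1+|\zeta|^2\xi^2)}\xi+w(c\xi)\frac{2b\,\Re\zeta}{1+|\zeta|^2\xi^2}\right]d\xi.
\end{equation}
It is smooth in $(\zeta,b)$, and $U_c(0,b)=0$ and $U_c(-\zeta,-b)=U_c(\zeta,b)$.

Two more functions will be needed. For $y\ge0$ let
\[
V(y)=\int_0^\infty\log(1+yu)\,e^{-u}\frac{du}u.
\]
It is concave, and $V'(y)=\int_0^\infty\frac{e^{-u}}{1+yu}\,du\ge\frac1{1+y}$ by Jensen's inequality. Thus
\begin{equation}\label{V}
V(y)-\log(1+y)\ \text{ is nonnegative and nondecreasing.}
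\end{equation}
For $s,a\ge0$ let
\begin{equation}\label{Lam}
\Lambda(s,a)=\int_s^{s+a}\log\frac{s+a}c\,dc=a-s\log\Big(1+\frac as\Big)=\int_0^a\frac{y\,dy}{s+y},
\end{equation}
where $\Lambda(0,a)=a$. The last expression shows that $\Lambda$ decreases in $s$.

The two central estimates are the following.

\begin{lemma}\label{real}
Let $m\ge1$ and let $T$ be a real trigonometric polynomial of degree at most $m$. Assume that $a=\widehat T(-m)$ satisfies $\Re a\ge0$. Then for $c>0$
\[
\int_\T U_c(T(x),2\cos mx)\ge\frac8{\pi^2}V\Big(\frac{\Re a}c\Big).
\]
\end{lemma}

\begin{lemma}\label{complex}
Let $Y$ be a Gaussian random variable with mean $0$ and variance $1/3$. Then for $c>0$, $|b|\le2$ and $\zeta\in\C$
\[
U_c(\zeta,b)\ge\mathbf E\,U_c(\Re\zeta+Y\Im\zeta,b).
\]
\end{lemma}

They yield a lower bound for $\|f\|_1$ in terms of the moduli of the coefficients alone.

\begin{lemma}\label{master}
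Let $f$ be a sum \eqref{f} with all $a_k\ne0$, and put $d_k=\min\big\{\sum_{j<k}|a_j|,\ \sum_{j>k}|a_j|\big\}$. Then
\begin{equation}\label{eqmaster}
\|f\|_1\ge\frac4{\pi^2}\sum_{k=1}^N\Lambda(d_k,|a_k|).
\end{equation}
If $N\ge2$ and $|a_k|\ge1$ for all $k$, then $0.712$ may be added to the sum in \eqref{eqmaster}.
\end{lemma}

We first deduce the theorem, and prove the three lemmas afterwards.

\begin{proof}[Proof of Theorem~\ref{main1}]
The case $N=1$ is clear, so let $N\ge2$. Put $M_1=\lfloor N/2\rfloor$ and $M_2=N-M_1$. For $b_1,\dots,b_M>0$, with partial sums $s_k=b_1+\dots+b_k$ and $s_0=0$, define
\[
\Sigma(b_1,\dots,b_M)=\sum_{k=1}^M\Lambda(s_{k-1},b_k).
\]
Since $\Lambda$ decreases in its first variable,
\begin{equation}\label{split}
\sum_{k=1}^N\Lambda(d_k,|a_k|)\ge\Sigma(|a_1|,\dots,|a_{M_1}|)+\Sigma(|a_N|,\dots,|a_{M_1+1}|).
\end{equation}

Assume that all $b_k\ge1$. The function $\psi=\Gamma'/\Gamma$ satisfies $\psi(s)<\log s<\psi(s+1)$ for $s>0$. Hence
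\[
\log\frac{\Gamma(s_k+1)}{\Gamma(s_{k-1}+1)}=\log s_k+\int_{s_{k-1}+1}^{s_k}\psi(s)\,ds\le b_k\log s_k.
\]
By the first expression in \eqref{Lam},
\[
\Sigma(b_1,\dots,b_M)=\sum_{k=1}^Mb_k\log s_k-\int_0^{s_M}\log c\,dc\ge h(s_M),
\]
where $h(s)=\log\Gamma(s+1)-s\log s+s$. Now $h'(s)=\psi(s+1)-\log s>0$ and $s_M\ge M$. So Robbins' form of Stirling's formula \cite{Ro} gives
\[
h(s_M)\ge h(M)\ge\frac12\log(2\pi M)+\frac1{12M+1}.
\]

It follows that the right side of \eqref{split} is at least $\log(\pi N)$. For even $N$ this is immediate. For $N=2M+1$ we use in addition that
\[
\log N-\frac12\log\big(4M(M+1)\big)\le\frac1{8M(M+1)}\le\frac1{12M+1}.
\]
By Lemma~\ref{master},
\[
\|f\|_1\ge\frac4{\pi^2}\big(\log N+\log\pi+0.712\big)>\frac4{\pi^2}\log N+\frac34.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{master}]
\textbf{Step 1: complex polynomials.}
Let $P$ be a trigonometric polynomial of degree $m\ge1$ with $\widehat P(-m)=p>0$ and $\widehat P(m)=q>0$. For real $y$, the real polynomial $\Re P+y\Im P$ has the coefficient $\frac{p+q}2+y\frac{p-q}{2i}$ at the frequency $-m$. Its real part is $\frac{p+q}2$. By Lemma~\ref{complex}, Fubini's theorem, Lemma~\ref{real} and the concavity of $V$,
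\begin{equation}\label{step}
\int_\T U_c(P(x),2\cos mx)\ge\frac8{\pi^2}V\Big(\frac{p+q}{2c}\Big)\ge\frac4{\pi^2}\left[V\Big(\frac pc\Big)+V\Big(\frac qc\Big)\right].
\end{equation}

\textbf{Step 2: a single term.}
We claim that
\begin{equation}\label{single}
\Psi(c,r)\ge\frac4{\pi^2}\Lambda(c,r)\qquad(c,r\ge0).
\end{equation}
This is clear for $c=0$, so let $c>0$. By Lemma~\ref{vw}, $2w$ is a probability density on $(0,\infty)$, and $-w'\ge w$. Thus $w(t+u)\le e^{-t}w(u)$, and so $\int_t^\infty2w\le e^{-t}$. Consequently $\int_0^\infty2w\varphi\ge\int_0^\infty e^{-t}\varphi(t)\,dt$ for every positive decreasing $\varphi$. Using $1+y^2\le e^y$ for $y\ge0$, we get
\[
\partial_r\Psi(c,r)=\frac{4r}{\pi^2c}\int_0^\infty\frac{2w(t)\,dt}{1+r^2t^2/c^2}\ge\frac{4r}{\pi^2c}\int_0^\infty e^{-t-rt/c}\,dt=\frac4{\pi^2}\,\frac r{c+r}.
\]
Integration in $r$ gives \eqref{single}.

\textbf{Step 3: removing the coefficients.}
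Write $a_k=\epsilon_k|a_k|$, $s_k=|a_1|+\dots+|a_k|$, $s_0=0$ and $S=s_N$. For $0\le c\le S/2$ put
\[
f_c(x)=\sum_{k=1}^N\epsilon_k\,\big|[s_{k-1},s_k]\cap[c,S-c]\big|\,e^{in_kx},\qquad\beta(c)=\int_\T\Psi(c,f_c),
\]
where $|I|$ is the length of an interval $I$. Then $\beta$ is continuous and $\beta(0)=\|f\|_1$.

Choose $j$ with $s_{j-1}\le S/2\le s_j$. Replacing $f$ by $\bar f$ reverses the order of the terms, so we may assume that $s_{j-1}\le S-s_j$. Put $c_*=S-s_j$. Then $f_{c_*}$ is a single term of modulus $s_j-c_*\ge0$, while $f_c$ has at least two nonzero terms for $c<c_*$.

Let $c$ run over an open subinterval of $(0,c_*)$ which contains none of the points $s_k$ and $S-s_k$. There are fixed indices $k<l$ with $c\in(s_{k-1},s_k)$ and $S-c\in(s_{l-1},s_l)$. The first and the last coefficient of $f_c$ have moduli
\[
p(c)=s_k-c,\qquad q(c)=S-c-s_{l-1}.
\]
Since $n_k\ne n_l$, there are $x_0\in\R$ and a unimodular $\eta$ with $\eta\epsilon_ke^{in_kx_0}=\eta\epsilon_le^{in_lx_0}=1$. The polynomial
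\[
P_c(x)=\eta\,e^{-i(n_k+n_l)x}f_c(2x+x_0)
\]
has degree $m=n_l-n_k$ and satisfies
\[
\widehat{P_c}(-m)=p(c),\qquad\widehat{P_c}(m)=q(c),\qquad\partial_cP_c(x)=-2\cos mx.
\]
Also $\beta(c)=\int_\T\Psi(c,P_c)$. Hence $-\beta'(c)=\int_\T U_c(P_c(x),2\cos mx)$. We apply \eqref{step}, integrate over $(0,c_*)$, and use \eqref{single} at $c_*$. This gives
\begin{equation}\label{total}
\frac{\pi^2}4\|f\|_1\ge\Lambda(c_*,s_j-c_*)+\int_0^{c_*}\left[V\Big(\frac{p(c)}c\Big)+V\Big(\frac{q(c)}c\Big)\right]dc.
\end{equation}

By \eqref{V} we may replace $V(y)$ here by $\log(1+y)$. From \eqref{Lam} we obtain
\begin{align*}
\Lambda(c_*,s_j-c_*)+\int_0^{c_*}\log\Big(1+\frac{p(c)}c\Big)dc&=\sum_{k\le j}\Lambda(s_{k-1},|a_k|),\\
\int_0^{c_*}\log\Big(1+\frac{q(c)}c\Big)dc&=\sum_{k>j}\Lambda(S-s_k,|a_k|).
\end{align*}
By the choice of $j$, we have $d_k=s_{k-1}$ for $k\le j$ and $d_k=S-s_k$ for $k>j$. This proves \eqref{eqmaster}.

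\textbf{Step 4: the additional constant.}
Let $N\ge2$ and $|a_k|\ge1$. Then $c_*\ge1$, and $p(c),q(c)\ge1-c$ for $0<c<1$. By \eqref{V}, the amount discarded from \eqref{total} in passing to the logarithm is at least
\[
2\int_0^1\left[V\Big(\frac{1-c}c\Big)-\log\frac1c\right]dc=2(\kappa-1),\qquad\kappa=\int_0^\infty\frac{\log u}{u-1}\,e^{-u}\,du.
\]
Here we used $\int_0^1\log\big(1+u\frac{1-c}c\big)dc=\frac{u\log u}{u-1}$. On $(0,1)$ we use $e^{1-u}\ge1+(1-u)+\frac12(1-u)^2$. On $(1,\infty)$ we use $\frac{\log u}{u-1}\ge\frac2{u+1}$ and Jensen's inequality. The result is
\[
e\kappa\ge\Big(\frac{\pi^2}6+1+\frac38\Big)+\frac23.
\]
So $\kappa>1.356$ and $2(\kappa-1)>0.712$.
\end{proof}

For the proof of Lemma~\ref{real} we translate Theorem~\ref{hein} into a statement about trigonometric polynomials.

\begin{lemma}\label{measure}
Let $m\ge1$ and let $T$ be a real trigonometric polynomial of degree at most $m$. There is a positive measure $\mu$ on $\C\setminus\{0\}$ with $\int|z|\,d\mu<\infty$ and with the following property. Let $\phi:\R^2\to\R$ be a Borel function with $\phi(0,b)=0$ and $\phi(-t,-b)=\phi(t,b)$. Then
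\begin{multline}\label{eqmeasure}
\int\!\!\int_\T\phi\big(2\Re(e^{-i\alpha}z),2\cos\alpha\big)\,d\sigma(\alpha)\,d\mu(z)\\
=\int_0^1\!\!\int_\T\phi\big(\tau T(x),2\cos mx\big)\,d\sigma(x)\,\frac{1-\tau}\tau\,d\tau,
\end{multline}
provided that $\phi\ge0$, or that the right side is finite for $|\phi|$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{measure}]
Let $n=2m$ and write $e^{imx}T(x)=G(e^{ix})$, where $G(z)=\sum_{j=0}^ng_jz^j$. Since $T$ is real, $g_{n-j}=\bar g_j$. Let $R$ be the nilpotent shift on $\C^n$, and put
\[
X=\sum_{j=0}^{n-1}g_jR^j=A_1+iA_2,
\]
with $A_1$ and $A_2$ Hermitian. For $J=e^{2i\alpha}$, the matrix $R_J=R+J(R^*)^{n-1}$ has the characteristic polynomial $\lambda^n-J$, and $R_J^j=R^j+J(R^*)^{n-j}$ for $1\le j\le n$. Therefore $G(R_J)=X+JX^*$, that is,
\[
e^{-i\alpha}G(R_J)=2\cos\alpha\,A_1+2\sin\alpha\,A_2.
\]
The eigenvalues of $R_J$ are $e^{ix_k}$, where $x_k=(\alpha+k\pi)/m$ and $0\le k<n$. So the eigenvalues of $2\cos\alpha\,A_1+2\sin\alpha\,A_2$ are $(-1)^kT(x_k)$. Note also that $\cos mx_k=(-1)^k\cos\alpha$.

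Identify $\R^2$ with $\C$, and let $\mu$ be the restriction of $\frac1n\mu_{A_1,A_2}$ to $\C\setminus\{0\}$. The choice $g(t)=|t|$ in \eqref{eqhein} shows that $\int|z|\,d\mu<\infty$. In particular $\mu$ is $\sigma$-finite. By monotone convergence, \eqref{eqhein} holds for every Borel function $g\ge0$ with $g(0)=0$. Let $\phi\ge0$ and take $g(t)=\phi(t,2\cos\alpha)$. By the symmetry of $\phi$,
\[
\int\phi\big(2\Re(e^{-i\alpha}z),2\cos\alpha\big)d\mu(z)=\int_0^1\frac1n\sum_{k=0}^{n-1}\phi\big(\tau T(x_k),2\cos mx_k\big)\frac{1-\tau}\tau\,d\tau.
\]
Averaging over $\alpha\in[0,2\pi]$ gives \eqref{eqmeasure}. For general $\phi$, consider the positive and negative parts.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{real}]
Let $\mu$ be the measure of Lemma~\ref{measure}. We use \eqref{eqmeasure} twice, first for the function to be estimated and then for its minorant.

\textbf{The function $U_c$.}
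The substitution $\xi\mapsto\xi/(2|\cos\alpha|)$ in \eqref{Psi} and Lemma~\ref{vw}(c) give
\[
\Phi(c,z):=\int_\T\Psi\big(c,2\Re(e^{-i\alpha}z)\big)d\sigma(\alpha)=\frac4{\pi^2}\int_0^\infty e^{-c\xi}\log(1+|z|^2\xi^2)\frac{d\xi}{\xi^2}.
\]
The derivative of $2\Re(e^{-i\alpha}z)$ with respect to $z_1=\Re z$ is $2\cos\alpha$. Hence
\begin{align*}
W(z):=\int_\T U_c\big(2\Re(e^{-i\alpha}z),2\cos\alpha\big)d\sigma(\alpha)&=-\partial_c\Phi+\partial_{z_1}\Phi\\
&=\frac4{\pi^2}\int_0^\infty e^{-c\xi}K(\xi z)\frac{d\xi}\xi,
\end{align*}
with $K$ as in \eqref{minor}.

For a $C^2$ function $g$ on $\R$ or on $\C$, define
\[
\mathcal Lg(z)=\frac{d^2}{d\tau^2}\big[\tau g(\tau z)\big]\Big|_{\tau=1}.
\]
If $g(0)=0$, then Taylor's formula for $\tau\mapsto\tau g(\tau t)$ shows that $H\mathcal Lg=g$. Apply \eqref{eqmeasure} to $\phi(\cdot,b)=\mathcal LU_c(\cdot,b)$, which is $O(|t|)$ on bounded sets. We get
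\[
\int_\T U_c(T(x),2\cos mx)=\int\mathcal LW\,d\mu.
\]
Now
\[
\tau W(\tau z)=\frac4{\pi^2}\int_0^\infty\tau e^{-c\xi/\tau}K(\xi z)\frac{d\xi}\xi,
\]
and the second derivative of $\tau e^{-c\xi/\tau}$ at $\tau=1$ is $c^2\xi^2e^{-c\xi}$. As $|K(z)|\le3|z|$, Fubini's theorem applies and gives
\begin{equation}\label{rep}
\int_\T U_c(T(x),2\cos mx)=\frac{4c^2}{\pi^2}\int_0^\infty\xi e^{-c\xi}\int K(\xi z)\,d\mu(z)\,d\xi.
\end{equation}
The weight $\xi e^{-c\xi}$ is positive, so we can use \eqref{minor} in \eqref{rep}.

\textbf{The minorant.}
Let $G$ be as in the proof of Lemma~\ref{measure}, so that $G(0)=a$. For $u>0$, the function $\log|1+z^{2m}+uG(z)|$ is subharmonic, and $\log|1+z^{2m}|$ has mean zero on the unit circle. By the sub-mean value property,
\begin{equation}\label{submean}
\int_\T\log\Big|1+\frac{uT(x)}{2\cos mx}\Big|\ge\log|1+ua|\ge\log(1+u\Re a)\ge0.
\end{equation}
Since $\log(1+y)\le\sqrt y$, the positive part of the integrand has integral at most $C_T\sqrt u$, where $C_T$ depends only on $T$. By \eqref{submean}, the same is true for the negative part.

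Thus, for $\xi>0$, we may apply \eqref{eqmeasure} to $\phi(t,b)=\log|1+\xi t/b|$, where we set $\phi=0$ if $b=0$ or $b+\xi t=0$. For $z=z_1+iz_2\ne-1/\xi$, the inner integral on the left side of \eqref{eqmeasure} equals
\[
\int_\T\log\big|(1+\xi z_1)\cos\alpha+\xi z_2\sin\alpha\big|-\int_\T\log|\cos\alpha|=\log|1+\xi z|.
\]
For all but countably many $\xi$, the point $-1/\xi$ is not an atom of $\mu$. For these $\xi$, the relations \eqref{minor}, \eqref{eqmeasure} and \eqref{submean} give
\[
\int K(\xi z)\,d\mu(z)\ge2\int\log|1+\xi z|\,d\mu(z)\ge2\int_0^1\log(1+\tau\xi\Re a)\frac{1-\tau}\tau\,d\tau.
\]
Insert this into \eqref{rep} and put $u=\tau\xi$. Since $c^2\int_u^\infty(\xi-u)e^{-c\xi}d\xi=e^{-cu}$, we arrive at
\[
\int_\T U_c(T(x),2\cos mx)\ge\frac8{\pi^2}\int_0^\infty\log(1+u\Re a)\,e^{-cu}\frac{du}u=\frac8{\pi^2}V\Big(\frac{\Re a}c\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{complex}]
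Fix $c$ and $b$, and put $u(t,\lambda)=U_c(t+i\sqrt\lambda,b)$ for $t\in\R$ and $\lambda\ge0$. By \eqref{U2}, $u$ is smooth. For $\lambda$ in a bounded set, $u$ and its derivatives grow at most polynomially in $t$. It is enough to prove that
\begin{equation}\label{heat}
u_\lambda-\tfrac16u_{tt}\ge0.
\end{equation}
Indeed, \eqref{heat} implies that $\tau\mapsto\mathbf E\,u(t+\sqrt{\lambda-\tau}\,Y,\tau)$ is nondecreasing on $[0,\lambda]$. The lemma follows by comparing the values at the two endpoints, with $t=\Re\zeta$ and $\lambda=(\Im\zeta)^2$.

Let $r=\sqrt{t^2+\lambda}$ and $Q=\xi^{-2}+r^2$. We have
\[
\big(\partial_\lambda-\tfrac16\partial_t^2\big)\log Q=\frac23\Big(\frac1Q+\frac{t^2}{Q^2}\Big),\qquad\partial_t\Big(\frac1Q+\frac{t^2}{Q^2}\Big)=-\frac{4t^3}{Q^3}.
\]
Therefore
\[
\frac{3\pi^2}8\big(u_\lambda-\tfrac16u_{tt}\big)=\int_0^\infty\left[\xi v(c\xi)\Big(\frac1Q+\frac{t^2}{Q^2}\Big)-4b\,w(c\xi)\frac{t^3}{Q^3}\right]\frac{d\xi}{\xi^2}.
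\]
This is positive for $t=0$, so let $t\ne0$. We use $|b|\le2$, $|t|\le r$ and Lemma~\ref{vw}(b), and then substitute $x=r\xi$. The right side is at least
\[
\frac{|t|^3}{r^3}\int_0^\infty w(c\xi)\left[\frac{4\xi}\pi\Big(\frac1Q+\frac{r^2}{Q^2}\Big)-\frac{8r^3}{Q^3}\right]\frac{d\xi}{\xi^2}=\frac{|t|^3}{r^5}\int_0^\infty w\Big(\frac{cx}r\Big)\Theta'(x)\,dx,
\]
where
\begin{equation}\label{Theta}
\Theta(x)=\int_0^x\left[\frac{4y(1+2y^2)}{\pi(1+y^2)^2}-\frac{8y^4}{(1+y^2)^3}\right]dy.
\end{equation}
After integration by parts, the last integral becomes $\frac cr\int_0^\infty v(cx/r)\Theta(x)\,dx$. By Lemma~\ref{theta} below, $\Theta\ge0$. This proves \eqref{heat}.
\end{proof}

\section{Proof of Theorem~\ref{main2}}
We need a second estimate for the sum $\Sigma$ that appears in \eqref{split}.

\begin{lemma}\label{hardy}
For $b_1,\dots,b_M>0$,
\[
\Sigma(b_1,\dots,b_M)\ge\frac12\sum_{k=1}^Mb_k\Big(\frac1k+\frac1M\Big).
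\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main2}]
By continuity we may assume that all $a_k\ne0$. The case $N=1$ is trivial, so let $N\ge2$. The inequality \eqref{split} holds for all such coefficients. If $M\in\{M_1,M_2\}$ and $k\le M$, then $M\le N+1-k$. So by Lemma~\ref{hardy} the right side of \eqref{split} is at least
\[
\frac12\sum_{k=1}^N|a_k|\left(\frac1k+\frac1{N+1-k}\right).
\]
Now \eqref{eq2} follows from \eqref{eqmaster}.

For $f=D_N$ the left side of \eqref{eq2} exceeds $2\log N$. Letting $N\to\infty$ and using \eqref{leb}, we see that the constant $\pi^2/2$ cannot be lowered.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{hardy}]
Let $k\ge2$. We apply $\log y\le y-1$ with $y=\frac{(k-1)s_k}{ks_{k-1}}$, and then the trapezoid bound $\log\frac k{k-1}\le\frac12\big(\frac1{k-1}+\frac1k\big)$. This gives
\[
\Lambda(s_{k-1},b_k)\ge\frac{s_k}k-s_{k-1}\log\frac k{k-1}\ge\frac{b_k}{2k}+\frac12\Big(\frac{s_k}k-\frac{s_{k-1}}{k-1}\Big).
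\]
Also $\Lambda(0,b_1)=\frac12b_1+\frac12s_1$. Summation over $k$ completes the proof.
\end{proof}

\section{Appendix}
Here we prove the two facts about functions of one variable that were used in Section~4.

\begin{proof}[Proof of Lemma~\ref{vw}]
From $s+t^2/s\ge s/2+\sqrt2\,t$ we get $v(t)\le2e^{-\sqrt2\,t}$. Integrating first in $t$, we find
\[
w(0)=\frac{\sqrt\pi}2\int_0^\infty\sqrt s\,e^{-s}ds=\frac\pi4,\qquad\int_0^\infty w=\int_0^\infty tv(t)\,dt=\frac12\int_0^\infty se^{-s}ds=\frac12.
\]
This is (a).

The function $s+t^2/s$ is jointly convex for $s>0$. So $v$ is log-concave by Pr\'ekopa's theorem \cite{Pr}. Since $v(0)=1$, it follows that $v(t+u)\le v(t)v(u)$ for $t,u\ge0$. Integration in $u$ gives $w(t)\le\frac\pi4v(t)$, which is (b).

For (c), put $y=\tan\alpha$ and consider
\[
I(t)=\frac2\pi\int_0^{\pi/2}v\Big(\frac t{2\cos\alpha}\Big)d\alpha=\frac2\pi\int_0^\infty\!\!\int_0^\infty e^{-s-t^2(1+y^2)/(4s)}\,ds\,\frac{dy}{1+y^2}.
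\]
We differentiate in $t>0$ and integrate in $y$. By the classical subordination formula,
\[
-I'(t)=\frac1{\sqrt\pi}\int_0^\infty e^{-s-t^2/(4s)}\frac{ds}{\sqrt s}=e^{-t}.
\]
As $I(\infty)=0$, we have $I(t)=e^{-t}$. Integrating this identity over $(t,\infty)$ gives (c).
\end{proof}

\begin{lemma}\label{theta}
The function \eqref{Theta} is nonnegative on $[0,\infty)$.
\end{lemma}

\begin{proof}
We have
\[
\Theta(x)=\frac4\pi\Big(\log(1+x^2)-\frac{x^2}{2(1+x^2)}\Big)-3\arctan x+\frac{x(3+5x^2)}{(1+x^2)^2}
\]
and
\[
\Theta'(x)=\frac{4x\,\Pi(x)}{\pi(1+x^2)^3},\qquad\Pi(x)=2x^4-2\pi x^3+3x^2+1.
\]
By Descartes' rule, $\Pi$ has at most two positive zeros. Further, $\Pi(0)>0$ and $-0.3<\Pi(2.5)<0<\Pi(2.6)$. Hence the minimum of $\Theta$ on $[0,\infty)$ is attained either at $0$, where $\Theta=0$, or in the interval $(2.5,2.6)$.

On this interval $\Pi'(x)=2x(4x^2-3\pi x+3)>0$. So there $\Pi>-0.3$ and $\Theta'>-0.003$. Finally, since $\log7.25>1.98$ and $\arctan2.5<1.1903$,
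\[
\Theta(2.5)=\frac4\pi\Big(\log7.25-\frac{25}{58}\Big)-3\arctan2.5+\frac{1370}{841}>0.03.
\]
Thus $\Theta>0$ on $[2.5,2.6]$.
\end{proof}

\end{document}
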